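\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Edge-Coloring Bipartite Graphs in $O(m\log\log m)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how quickly the $m$ edges of a bipartite multigraph of maximum degree $\Delta$ can be colored with $\Delta$ colors. The best bound known to us is $O(m\log\Delta)$, due to Cole, Ost, and Schirra (2001). When $\Delta$ is a power of two, the same bound dates from 1976. We give a Las Vegas algorithm with expected running time $O(m\log\log m)$.

The main step splits any regular bipartite multigraph into \emph{exactly} regular subgraphs of polylogarithmic degree, in \emph{linear} expected time. We decompose the graph into expanders, divide the few edges between expanders deterministically, and deal out the other edges at random. The degrees in each class are then corrected using a small random reserve of edges. The correction exists, and is found quickly, because each Hall witness set in the reserve exceeds its demand by a constant fraction of the corresponding cut. This adapts the correspondence between witness sets and cuts that Goel, Kapralov, and Khanna used to find a single perfect matching.

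As a further application, we color any simple graph on $n$ vertices with $\Delta+O(\sqrt{\Delta\log n})$ colors in $O(m\log\log n)$ expected time.
\end{abstract}

\section{Introduction}

An edge coloring of a graph assigns colors to the edges so that edges with a common endpoint get different colors. By K\"onig's theorem~\cite{konig}, a bipartite multigraph with $m$ edges and maximum degree $\Delta$ can be colored with $\Delta$ colors, and no fewer suffice. Computing such a coloring is the basic step in timetabling, in scheduling unit-length transfers, and in routing permutations through Clos networks. The problem reduces in linear time to partitioning a regular bipartite multigraph into perfect matchings.

The fastest algorithms for this problem work by repeated halving. Taking alternate edges along Euler tours splits a regular bipartite graph of even degree into two regular graphs of half the degree. If $\Delta$ is a power of two, this gives a coloring in $O(m\log\Delta)$ time~\cite{gabow,gk}. For other degrees one must also remove perfect matchings along the way. After work by Cole and Hopcroft~\cite{ch}, Schrijver~\cite{schrijver}, and Kapoor and Rizzi~\cite{kr}, Cole, Ost, and Schirra~\cite{cos} found such a matching in linear time and obtained $O(m\log\Delta)$ for every $\Delta$.

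To our knowledge this bound has not been improved since, even with randomization and even when $\Delta$ is a power of two. Goel, Kapralov, and Khanna showed that one perfect matching of a regular bipartite graph can be found in sublinear time~\cite{gkk1,gkk2}, eventually reaching $O(n\log n)$ on $n$ vertices~\cite{gkk3}. Applying this $\Delta$ times costs $O(m\log n)$. The almost-linear algorithms for flows and matchings~\cite{flow,openai} carry overheads far above $\log m$. Faster algorithms are known when extra colors are allowed: Assadi~\cite{assadi} colors simple graphs of sufficiently large degree with $(1+\epsilon)\Delta$ colors in $O(m\log(1/\epsilon))$ expected time. The algorithm of Assadi et al.~\cite{vizing} for Vizing's theorem again takes $O(m\log\Delta)$ time. This leaves the question of whether an optimal bipartite edge coloring can be found in $o(m\log\Delta)$ time.

\paragraph{Our Results and Techniques:}
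We answer this question positively whenever $\Delta$ is more than polylogarithmic.

\begin{theorem}\label{thm:main}
A bipartite multigraph with $m$ edges and maximum degree $\Delta$ can be edge-colored with $\Delta$ colors in $O(m\log\log m)$ expected time.
\end{theorem}

The output is always correct. For simple graphs on $n$ vertices the bound is $O(m\log\log n)$, and for $\Delta=m^{\Omega(1)}$ it saves a factor of order $\log m/\log\log m$. Theorem~\ref{thm:main} follows from a linear-time reduction to small degrees.

\begin{theorem}\label{thm:split}
The $m$ edges of a regular bipartite multigraph can be partitioned, in $O(m)$ expected time, into regular spanning subgraphs of degree $O(\log^{56}m)$.
\end{theorem}

We have not tried to optimize the exponent. We also stress that we do not obtain a linear-time coloring algorithm, and that for $\Delta\le\log^{O(1)}m$ we do not improve on~\cite{cos}. Theorem~\ref{thm:split} shows that this range of degrees is the only one left: a linear-time algorithm for polylogarithmic degrees would give one for all degrees.

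To prove Theorem~\ref{thm:split}, we would like to deal the edges of a $d$-regular graph into $k$ classes at random, in one pass, and then correct the degrees. Each class is a uniform sample of the graph, and such a sample need not contain even one perfect matching~\cite{gkk1}. Goel, Kapralov, and Khanna~\cite{gkk2} got around this for a single sample. They showed that the edge sets which must be hit in order to satisfy Hall's condition, called \emph{witness sets}, correspond to cuts of comparable size. A sampling scheme that preserves cuts, such as that of Bencz\'ur and Karger~\cite{bk}, therefore preserves a perfect matching. They made this scheme affordable by running it on a uniform sample of the input. We use both of these ideas.

Coloring presents two further difficulties. The first is that cut-preserving schemes keep weakly connected edges with high probability, whereas we can give each edge to only one class. We therefore do not sample such edges at all. We decompose the graph into expanders, computing the decomposition on a uniform sample. The edges between expanders are few enough to be divided by Euler tours, in such a way that the total degree error of every class is exactly zero within every expander.

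The second difficulty is that we can spend only constant time per edge, so we cannot run a matching algorithm on a whole class. Instead, each class receives a large random set of edges, which it keeps unconditionally, and a much smaller random \emph{reserve}, of which it needs about half at each vertex. Sampling preserves the cuts of each expander in every reserve. We show that each witness set in the reserve then exceeds its demand by a quarter of its cut. This surplus guarantees that the degrees can be corrected. It also keeps augmenting paths short, so the total time spent on the reserves is linear.

Several other ingredients have well-known precedents. The expander decomposition is that of Saranurak and Wang~\cite{sw}. Computing a partition on a sample, and then bounding the number of edges that cross it, is in the spirit of Karger, Klein, and Tarjan~\cite{kkt}. Setting aside a random reserve is the absorbing method of extremal combinatorics~\cite{rrs}. Short augmenting paths were exploited in expanders by Motwani~\cite{motwani}, and in regular graphs in~\cite{gkk2,dhp}.

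Our algorithm also has consequences for graphs that are not bipartite.

\begin{theorem}\label{thm:general}
A simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta$ can be edge-colored with $\Delta+O(\sqrt{\Delta\log n})$ colors in $O(m\log\log n)$ expected time.
\end{theorem}

For $\Delta=n^{\Omega(1)}$, the bounds of~\cite{assadi,vizing} for this number of colors are $O(m\log n)$.

\paragraph{Organization:}
Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:witness} relates witness sets to cuts and derives the degree-correction procedure. Section~\ref{sec:algo} describes and analyzes the sampling scheme. Section~\ref{sec:color} proves Theorems~\ref{thm:main} and~\ref{thm:split}, and Section~\ref{sec:general} treats general graphs.

\section{Preliminaries}\label{sec:prelim}

Graphs may have parallel edges unless they are called simple. We work on a word RAM with $\Theta(\log m)$-bit words, on which a random word can be drawn in constant time. The input is a list of edges, and we ignore isolated vertices.

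\subsection{Factors, Cuts, and Witness Sets}

Let $H=(P,Q,E)$ be a bipartite graph with vertex set $V=P\cup Q$. For $F\subseteq E$, let $\deg_F(v)$ be the number of edges of $F$ at $v$. Functions on vertices are extended to sets by summation, as in $\deg_F(S)=\sum_{v\in S}\deg_F(v)$. An \emph{$f$-factor} is a set $F\subseteq E$ with $\deg_F(v)=f(v)$ for all $v$. When $f$ is the constant $r$, we call it an \emph{$r$-factor}.

\begin{definition}
For $A\subseteq P$ and $B\subseteq Q$, the \emph{witness set} $W(A,B)$ consists of the edges between $A$ and $Q\setminus B$. We write $W'(A,B)$ for the edges between $B$ and $P\setminus A$. The \emph{cut} $C(A,B)=W(A,B)\cup W'(A,B)$ consists of all edges leaving $A\cup B$.
\end{definition}

An edge between $A$ and $B$ is counted in both $\deg_F(A)$ and $\deg_F(B)$. Hence every $F\subseteq E$ satisfies
\begin{equation}\label{eq:net}
|F\cap W(A,B)|-|F\cap W'(A,B)|=\deg_F(A)-\deg_F(B).
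\end{equation}
In particular, an $f$-factor must use at least $f(A)-f(B)$ edges of $W(A,B)$. We call this number the \emph{demand} of the pair $(A,B)$.

\begin{definition}
A graph on vertex set $V$ has \emph{expansion} $h$ if at least $h\min\{|S|,|V\setminus S|\}$ edges leave each set $S\subseteq V$.
\end{definition}

\subsection{Known Algorithms and Tail Bounds}

\begin{theorem}[Cole, Ost, and Schirra~\cite{cos}]\label{thm:cos}
A perfect matching of a regular bipartite multigraph with $m$ edges can be found in $O(m)$ time. A bipartite multigraph with $m$ edges and maximum degree $\Delta$ can be edge-colored with $\Delta$ colors in $O(m\log(2\Delta))$ time.
\end{theorem}

\begin{theorem}[Saranurak and Wang~\cite{sw}]\label{thm:sw}
There is a randomized algorithm that takes a graph $Z$ with $M$ edges and a number $\phi\in(0,1)$, and with probability at least $9/10$ does the following. In $O(\phi^{-1}M\log^4M)$ time it returns a partition of the vertices such that
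\begin{enumerate}
\item $O(\phi M\log^3M)$ edges join different parts, and
\item for each part $X$ and each $S\subseteq X$, at least $\phi\min\{\deg_Z(S),\deg_Z(X\setminus S)\}$ edges join $S$ to $X\setminus S$.
\end{enumerate}
\end{theorem}

The degrees in the second condition are taken in all of $Z$, as in the stronger form of the guarantee given in~\cite{sw}.\footnote{The case of parallel edges follows from the simple case. Subdivide every edge, run the algorithm, and restrict the parts to the original vertices. An original edge between different parts has a half that joins different parts. Given $S\subseteq X$, add to $S$ the adjacent subdividing vertices in the same part. Each edge that leaves the resulting set within that part is half of a distinct original edge from $S$ to $X\setminus S$.}

We use the following Chernoff bounds for a sum $Y$ of independent indicator variables with mean $\mu$:
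\begin{equation}\label{eq:chernoff}
\Pr[Y\le\mu/2]\le e^{-\mu/8},\qquad
\Pr[|Y-\mu|\ge t]\le 2\exp\left(-\frac{t^2}{2\mu+2t/3}\right)\quad(t>0).
\end{equation}
The next two facts are standard. We prove them in Appendix~\ref{app:standard} to keep the paper self-contained.

\begin{lemma}\label{lem:regularize}
Coloring a bipartite multigraph with $m$ edges and maximum degree $\Delta$ with $\Delta$ colors reduces in $O(m)$ time to doing so for a $\Delta$-regular bipartite multigraph with at most $3m$ edges.
\end{lemma}

\begin{lemma}\label{lem:factor}
For any integer $0\le r\le d$, an $r$-factor of a $d$-regular bipartite multigraph with $m$ edges can be found in $O(m)$ time.
\end{lemma}

\section{Correcting Degrees in an Expander}\label{sec:witness}

In this section $H=(P,Q,E)$ is a bipartite graph on $N\ge2$ vertices, with expansion $h>0$ and maximum degree at most $D$. We are given an integer-valued function $f$ on its vertices such that
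\begin{equation}\label{eq:f}
f(P)=f(Q)\qquad\text{and}\qquad \left|f(v)-\tfrac12\deg_E(v)\right|\le h/4\quad\text{for all }v.
\end{equation}
Every degree is at least $h$, so $D\ge h$ and $f$ is positive. Our goal is the following theorem.

\begin{theorem}\label{thm:correct}
The graph $H$ has an $f$-factor, and one can be found in $O(|E|\,(D/h)\log N)$ time.
\end{theorem}

\subsection{Witness Sets Have a Surplus Proportional to Their Cuts}

\begin{lemma}\label{lem:surplus}
For all $A\subseteq P$ and $B\subseteq Q$,
\[
|W(A,B)|\ \ge\ f(A)-f(B)+\tfrac14|C(A,B)|.
\]
\end{lemma}

\begin{proof}
Put $S=A\cup B$, and omit the arguments of $W$, $W'$ and $C$. We have $|W|+|W'|=|C|$. Together with \eqref{eq:net} for $F=E$, this gives
\[
|W|=\tfrac12|C|+\tfrac12\bigl(\deg_E(A)-\deg_E(B)\bigr).
\]
Define $g(v)=\frac12\deg_E(v)-f(v)$ for $v\in P$, and $g(v)=f(v)-\frac12\deg_E(v)$ for $v\in Q$. Then
\[
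|W|=\tfrac12|C|+f(A)-f(B)+g(S).
\]
Since $\deg_E(P)=\deg_E(Q)$ and $f(P)=f(Q)$, we have $g(V)=0$, and so $g(S)=-g(V\setminus S)$. By \eqref{eq:f} and expansion,
\[
|g(S)|\le\tfrac h4\min\{|S|,|V\setminus S|\}\le\tfrac14|C|. \qedhere
\]
\end{proof}

In~\cite{gkk2}, witness sets are uncrossed so that a union bound over cuts can be applied to them. We do not need this step. Lemma~\ref{lem:surplus} is deterministic, and we will apply it after sampling, once the cuts and degrees of the sample are under control.

\subsection{Augmenting Paths Are Short}

Suppose that $F\subseteq E$ satisfies $\deg_F\le f$. Call $v$ \emph{unsaturated} if $\deg_F(v)<f(v)$. Direct the edges of $F$ from $Q$ to $P$, and the other edges from $P$ to $Q$. An \emph{augmenting path} is a directed path from an unsaturated vertex of $P$ to an unsaturated vertex of $Q$.

\begin{lemma}\label{lem:short}
If $\deg_F\le f$ and $F$ is not an $f$-factor, then there is an augmenting path of length at most $12(D/h)\ln N+2$.
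\end{lemma}

\begin{proof}
Because $f(P)=f(Q)$, both sides contain unsaturated vertices. Let $S_j$ be the set of vertices reachable in at most $j$ steps from the unsaturated vertices of $P$. Write $S_j=A\cup B$ with $A\subseteq P$ and $B\subseteq Q$, and suppose that every vertex of $B$ is saturated. By \eqref{eq:net} and Lemma~\ref{lem:surplus}, the number of arcs leaving $S_j$ is
\[
|W\setminus F|+|W'\cap F|=|W|-\deg_F(A)+\deg_F(B)\ \ge\ |W|-f(A)+f(B)\ \ge\ \tfrac14|C|.
\]
At most $D$ of these arcs enter any one vertex. With $\gamma=h/(4D)\le1/4$, it follows that
\[
|S_{j+1}|-|S_j|\ \ge\ \gamma\min\{|S_j|,N-|S_j|\}.
\]
As long as no unsaturated vertex of $Q$ has been reached, $|S_j|$ therefore grows by a factor of at least $1+\gamma$ per step until it exceeds $N/2$. This takes at most $\lceil2\gamma^{-1}\ln N\rceil$ steps. After that, $N-|S_j|$ is multiplied by at most $1-\gamma$ per step, and so it reaches zero within $\lceil\gamma^{-1}\ln N\rceil$ further steps. Hence some $S_j$ with $j\le3\gamma^{-1}\ln N+2$ contains an unsaturated vertex of $Q$.
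\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:correct}]
Join a source to each $v\in P$, and each $v\in Q$ to a sink, by an arc of capacity $f(v)$. Direct the edges of $H$ from $P$ to $Q$ with unit capacity. Integral flows correspond to sets $F$ with $\deg_F\le f$.

Run Dinic's blocking flow algorithm~\cite{dinic,et}. Each phase strictly increases the length of a shortest augmenting path. A phase takes $O(|E|)$ time by depth-first search, because $H$ is connected and each augmentation saturates every arc on its path other than possibly the first and last. By Lemma~\ref{lem:short}, the algorithm stops after $O((D/h)\log N)$ phases, and it stops at an $f$-factor.
\end{proof}

\section{Extracting Many Regular Subgraphs in Linear Time}\label{sec:algo}

Let $\ell$ be a power of two that exceeds a sufficiently large absolute constant, and set
\[
\psi=\ell^{-13},\qquad \eta=\ell^{-14},\qquad b=\ell^{56},\qquad h=\eta\psi b=\ell^{29}.
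\]
Throughout this section, $G=(P,Q,E)$ is a $d$-regular bipartite graph with $|P|=|Q|=n$. We assume that $d$ is a power of two, that $d\ge2b$, and that $nd\le2^\ell$. Put $k=d/b$. The notation $o(1)$ refers to $\ell\to\infty$.

\begin{theorem}\label{thm:half}
One can find $k/2$ edge-disjoint $b$-factors of $G$ in $O(nd)$ expected time.
\end{theorem}

We first describe two subroutines, and then the algorithm.

\subsection{Decomposition of the Graph}

Given a partition of $P\cup Q$, we call its parts \emph{pieces}. We write $L$ for the set of edges that join different pieces, and call the other edges \emph{internal}.

\begin{lemma}\label{lem:decompose}
There is an algorithm that, with probability at least $4/5$, computes in $O(nd)$ time a partition such that $G[X]$ has expansion $\psi d$ for every piece $X$, and $|L|=O(nd/\ell)$.
\end{lemma}

\begin{proof}
Form $Z$ by keeping each edge independently with probability $p=\ell^{-8}$. Note that $pd\ge\ell^{48}$ and $2n\le2^\ell$. We claim that the following hold with probability $1-o(1)$.
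\begin{enumerate}
\item[(a)] Every degree in $Z$ lies between $pd/2$ and $2pd$.
\item[(b)] Every partition crossed by $M\ge nd/\ell$ edges of $G$ is crossed by at least $pM/2$ edges of $Z$.
\end{enumerate}
Property (a) follows from \eqref{eq:chernoff} and a union bound over the vertices. For (b), there are at most $(2n)^{2n}\le e^{2n\ell}$ partitions, and each fails with probability at most $e^{-pnd/(8\ell)}\le e^{-n\ell^{47}/8}$.

Assume (a) and (b), and apply Theorem~\ref{thm:sw} to $Z$ with $\phi=\ell^{-4}$. The graph $Z$ has at most $2pnd$ edges, so this takes $O(\phi^{-1}pnd\,\ell^4)=O(nd)$ time. The resulting partition is crossed by $O(\phi pnd\,\ell^3)=O(pnd/\ell)$ edges of $Z$. By (b), it is crossed by $O(nd/\ell)$ edges of $G$. Finally, by (a), each $Z[X]$ has expansion $\phi pd/2\ge\psi d$. The same is true of its supergraph $G[X]$.
\end{proof}

\subsection{Dividing the Edges Between Pieces}

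For an edge set $F$ and a piece $X$, define
\[
\sigma_F(X)=\deg_F(X\cap P)-\deg_F(X\cap Q).
\]
Internal edges contribute nothing to this quantity. Hence
\begin{equation}\label{eq:sigma}
\sigma_L(X)=\sigma_E(X)=d\,\bigl(|X\cap P|-|X\cap Q|\bigr).
\end{equation}
Likewise, the edges of $L$ in any $b$-factor must contribute exactly $b(|X\cap P|-|X\cap Q|)$. An error here could never be corrected by internal edges, so we meet this condition exactly.

\begin{lemma}\label{lem:divide}
In $O(|L|\log k+kn)$ time, one can partition $L$ into sets $L_1,\dots,L_k$ such that for all $i$,
\begin{enumerate}
\item $|\deg_{L_i}(v)-\deg_L(v)/k|\le1$ for every vertex $v$, and
\item $\sigma_{L_i}(X)=b\,(|X\cap P|-|X\cap Q|)$ for every piece $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show how to halve a set $F\subseteq L$ for which every $\sigma_F(X)$ is even. Each piece then contains an even number of ends of edges of $F$. Pair up the ends at each vertex, leaving at most one over. Then pair up the leftover ends arbitrarily within each piece. Following edges and pairs alternately partitions $F$ into cyclic sequences. Traverse each sequence in one direction. Color an edge red if it is traversed from $P$ to $Q$, and blue otherwise. All of this takes $O(|F|+n)$ time.

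Each pair consists of an end at which the traversal arrives and an end from which it departs. A departing end is either a red end in $P$ or a blue end in $Q$, so it contributes $+1$ to $\sigma_{\rm red}(X)-\sigma_{\rm blue}(X)$. An arriving end contributes $-1$. Thus
\[
\sigma_{\rm red}(X)=\sigma_{\rm blue}(X)=\sigma_F(X)/2.
\]
Moreover, two ends paired at the same vertex have different colors. So each color has degree within $1/2$ of $\deg_F(v)/2$ at every vertex $v$.

Now apply this procedure recursively to $L$, to depth $\log_2k$. By \eqref{eq:sigma}, each set $F$ at depth $j$ has $\sigma_F(X)=2^{-j}d\,(|X\cap P|-|X\cap Q|)$. This is even for $j<\log_2k$, as the procedure requires, and at depth $\log_2k$ it gives the second property. The error in each degree is at most $\frac12+\frac14+\cdots\le1$, which gives the first. There are $k-1$ calls, and the sets at each depth partition $L$, so the running time is as claimed.
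\end{proof}

\subsection{The Sampling Scheme}

One attempt of the algorithm has four steps.

\begin{description}
\item[(S1)] Partition the vertices into pieces using Lemma~\ref{lem:decompose}.

\item[(S2)] Partition $L$ into $L_1,\dots,L_k$ using Lemma~\ref{lem:divide}.

\item[(S3)] Each internal edge independently picks a uniformly random index $i\in\{1,\dots,k/2\}$. It joins the \emph{kept set} $K_i$ with probability $(1-\eta)/2$, joins the \emph{reserve} $R_i$ with probability $\eta$, and otherwise joins neither.

\item[(S4)] For each $i\le k/2$, define
\[
f_i(v)=b-\deg_{L_i}(v)-\deg_{K_i}(v).
\]
Find an $f_i$-factor $F_i\subseteq R_i$ by applying Theorem~\ref{thm:correct} within each piece that has at least two vertices. Output $L_i\cup K_i\cup F_i$.
\end{description}

If step (S4) succeeds, then the $k/2$ output sets are disjoint $b$-factors by construction.

\paragraph{Correctness:}
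Fix an outcome of (S1) with the properties in Lemma~\ref{lem:decompose}. For each $i\le k/2$, an internal edge lies in $K_i$ with probability $(1-\eta)/k$, and in $R_i$ with probability $2\eta/k$. For a fixed $i$, different edges behave independently. Let $R_i[X]$ be the graph on the piece $X$ formed by the edges of $R_i$.

\begin{lemma}\label{lem:sample}
With probability $1-o(1)$, the following hold for all $i\le k/2$, all pieces $X$ and all vertices $v$.
\begin{enumerate}
\item $f_i(X\cap P)=f_i(X\cap Q)$.
\item $|f_i(v)-\frac12\deg_{R_i}(v)|\le h/4$.
\item $\deg_{R_i}(v)\le3\eta b=3h/\psi$.
\item $R_i[X]$ has expansion $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first property always holds. Indeed, $\sigma_{K_i}(X)=0$ because $K_i$ consists of internal edges, and so Lemma~\ref{lem:divide} gives
\[
f_i(X\cap P)-f_i(X\cap Q)=b\,(|X\cap P|-|X\cap Q|)-\sigma_{L_i}(X)=0.
\]

For the next two properties, let $a(v)=(d-\deg_L(v))/k$, which is at most $b$. By Lemma~\ref{lem:divide},
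\[
|b-\deg_{L_i}(v)-a(v)|\le1.
\]
The means of $\deg_{K_i}(v)$ and $\deg_{R_i}(v)$ are $(1-\eta)a(v)$ and $2\eta a(v)$, and both are at most $b$. Since $h\le b$, the bound \eqref{eq:chernoff} shows that each of these degrees differs from its mean by more than $h/8$ with probability at most
\[
2e^{-h^2/(192b)}=2e^{-\ell^2/192}.
\]
There are $nk\le2^\ell$ pairs $(v,i)$, so with probability $1-o(1)$ no such deviation occurs. In that case $f_i(v)$ is within $1+h/8$ of $\eta a(v)$, and $\frac12\deg_{R_i}(v)$ is within $h/16$ of $\eta a(v)$. The second property follows because $1+h/8+h/16\le h/4$. The third follows because $2\eta b+h/8\le3\eta b$.

For the last property, consider a set $S\subseteq X$ of size $s$, where $1\le s\le|X|/2$. At least $\psi ds$ edges of $G$ join $S$ to $X\setminus S$. The expected number of them in $R_i$ is at least $(2\eta/k)\psi ds=2hs$. By \eqref{eq:chernoff}, fewer than $hs$ of them lie in $R_i$ with probability at most $e^{-hs/4}$. Summing over $i$ and $S$, the failure probability is at most
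\[
k\sum_{s\ge1}(2n)^se^{-hs/4}\ \le\ 2^\ell\sum_{s\ge1}\bigl(2^\ell e^{-h/4}\bigr)^s=o(1). \qedhere
\]
\end{proof}

Suppose that the conclusions of Lemma~\ref{lem:sample} hold. If a piece is a single vertex $v$, then the first property says that $f_i(v)=0$, so there is nothing to correct. For every other piece $X$, the graph $R_i[X]$ and the function $f_i$ satisfy the hypotheses of Theorem~\ref{thm:correct} with $D=3h/\psi$. Hence step (S4) succeeds.

\paragraph{Running time:}
Step (S1) takes $O(nd)$ time. So does (S2), because $|L|=O(nd/\ell)$, $\log_2k\le\ell$ and $k\le d$. Step (S3) uses a constant number of random words per edge. Bucket sorting builds the graphs $R_i[X]$ and the functions $f_i$ in $O(nd+kn)=O(nd)$ time.

By the third property in Lemma~\ref{lem:sample}, the reserves together contain at most $(k/2)\cdot3\eta bn\le2\eta nd$ edges. Theorem~\ref{thm:correct} spends $O(\ell/\psi)$ time per edge on them. The total cost of (S4) is therefore
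\[
O(nd)+O(\eta nd\cdot\ell/\psi)=O(nd).
\]

\begin{proof}[Proof of Theorem~\ref{thm:half}]
By the analysis above, there is an absolute constant $c$ such that an attempt succeeds within $c\,nd$ steps with probability at least $4/5-o(1)\ge1/2$. Abort any attempt that runs longer. Check the degrees of the output in $O(nd)$ time, and start again if they are wrong or the attempt was aborted. The expected number of attempts is at most two.
\end{proof}

\section{An $O(m\log\log m)$ Time Coloring Algorithm}\label{sec:color}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let the input have degree $d$ and $m=nd$ edges. Choose $\ell$ to be the least power of two that is at least $\log_2m$ and exceeds the constant required in Section~\ref{sec:algo}. Then $b=\ell^{56}=O(\log^{56}m)$. We keep these values of $\ell$ and $b$ throughout.

Suppose first that $d$ is a power of two. If $d\le b$, output the graph itself. Otherwise $d\ge2b$, and Theorem~\ref{thm:half} gives $d/(2b)$ disjoint $b$-factors. Output them and delete their edges. What remains is a regular graph of degree $d/2$, on which we repeat the process. The expected time is $O(nd+nd/2+\cdots)=O(m)$.

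For general $d$, use Lemma~\ref{lem:factor} to extract a factor whose degree is the largest power of two not exceeding $d$. Treat this factor as above, and repeat on the remaining regular graph. Its degree is less than $d/2$, so the costs again form a geometric series with sum $O(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:regularize}, we may assume that the graph is $\Delta$-regular. Theorem~\ref{thm:split} partitions it into regular spanning subgraphs of degrees $d_1,d_2,\dots$, where each $d_j$ is $O(\log^{56}m)$ and $\sum_jd_j=\Delta$. Color the $j$th subgraph with its own $d_j$ colors using Theorem~\ref{thm:cos}. This takes $O(\log(2d_j))=O(\log\log m)$ time per edge, and it uses $\Delta$ colors in all.
\end{proof}

\section{Edge Colorings of General Graphs}\label{sec:general}

The classical reductions behind the theorems of Petersen and Shannon carry the new bound over to non-bipartite graphs.

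\begin{corollary}\label{cor:shannon}
In $O(m\log\log m)$ expected time, one can partition a regular loopless multigraph of even degree into $2$-factors. In the same time, one can edge-color any loopless multigraph of maximum degree $\Delta$ with $3\lceil\Delta/2\rceil$ colors.
\end{corollary}

\begin{proof}
Join the vertices of odd degree to a new vertex, orient the edges along Euler tours, and delete the new vertex. All in-degrees and out-degrees are now at most $\lceil\Delta/2\rceil$. Split each vertex into one copy for its outgoing arcs and one for its incoming arcs, and apply Theorem~\ref{thm:main} to the resulting bipartite graph.

In the original graph, each color class is a disjoint union of paths and cycles, which can be colored with three colors in linear time. If the graph is regular of even degree, then each class is a $2$-factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
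If $\Delta<2\ln n$, then Corollary~\ref{cor:shannon} already uses few enough colors. Otherwise, let $t=\lfloor\log_2(\Delta/\ln n)\rfloor$, and give every vertex an independent random string of $t$ bits. For $1\le j\le t$, let $E_j$ consist of the edges whose endpoints have strings that first differ in position $j$. Let $E_*$ consist of the edges whose endpoints have equal strings. Classifying an edge takes constant expected time. Each $E_j$ is bipartite, with sides determined by the $j$th bit.

Put $\mu_j=\Delta/2^j$, so that $\mu_j\ge\ln n$. Since the graph is simple, the degree of a vertex in $E_j$ is binomial with mean at most $\mu_j$. By \eqref{eq:chernoff}, it exceeds $\mu_j+6\sqrt{\mu_j\ln n}$ with probability at most $2n^{-6}$. The same bound with $j=t$ applies to $E_*$, and $\mu_t<2\ln n$. Thus with probability at least $1/2$ all of these degree bounds hold. We draw new strings until they do.

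Color each $E_j$ by Theorem~\ref{thm:main} and $E_*$ by Corollary~\ref{cor:shannon}, using disjoint palettes. The number of colors is at most
\[
\sum_{j=1}^t\left(\mu_j+6\sqrt{\mu_j\ln n}\right)+O(\log n)\ \le\ \Delta+O\bigl(\sqrt{\Delta\log n}\bigr).
\]
The edge sets are disjoint and $m\le n^2$, so the expected time is $O(m\log\log n)$.
\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{lem:regularize} and~\ref{lem:factor}}\label{app:standard}

\begin{proof}[Proof of Lemma~\ref{lem:regularize}]
On each side, repeatedly merge two vertices of degree at most $\Delta/2$ until at most one such vertex remains. Each side then has at most $2m/\Delta+1$ vertices. Add isolated vertices to make the sides equal in size.

The total shortfall from degree $\Delta$ is now the same on both sides. We can therefore add edges between deficient vertices until the graph is $\Delta$-regular. The result has at most $2m+\Delta\le3m$ edges, and any edge coloring of it restricts to an edge coloring of the original graph. Every step can be carried out in linear time.
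\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
The cases $r=0$ and $r=d$ are trivial, so assume $0<r<d$.

If $d$ is odd, find a perfect matching using Theorem~\ref{thm:cos} and add it to the answer. Continue on the rest of the graph with parameters $(d-1,r-1)$.

If $d$ is even, split the graph along Euler tours into two regular halves. If $r\ge d/2$, add one half to the answer and continue on the other with parameters $(d/2,r-d/2)$. Otherwise continue on either half with parameters $(d/2,r)$.

Each step takes time linear in the size of the current graph, and that size at least halves every two steps. The total time is $O(m)$.
\end{proof}

\end{document}
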